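# Embedded tubes about almost all closed geodesics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every closed negatively curved manifold of dimension at least three, all but an exponentially small proportion of the closed geodesics are simple. The same holds in every closed rank one manifold of nonpositive curvature. No genericity is assumed. This answers, for closed manifolds, the variable curvature question in the problem list of Burns and Matveev. For closed hyperbolic manifolds we also determine the limit distribution of the tube radius of a random closed geodesic.

## 1. Introduction

Let $M$ be a closed connected $C^\infty$ Riemannian $n$-manifold of nonpositive curvature. The *tube radius* $\operatorname{tub}(c)$ of a prime closed geodesic $c$ is half the least distance between distinct lifts of $c$ to the universal cover. It is the radius of the largest embedded open tube about $c$. For a multiply covered geodesic put $\operatorname{tub}(c)=0$. Thus $c$ is simple exactly when $\operatorname{tub}(c)>0$.

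### Previous results

Gabai and Trnkova [GT], completing work of Gabai, Meyerhoff and N. Thurston [GMT], showed that every closed orientable hyperbolic 3-manifold other than Vol3 has a geodesic with tube radius at least $\log(3)/2$. Whether there are always infinitely many geodesics of positive tube radius remained open, with special cases known [CR, Ku]. It was recently settled in constant curvature, in every dimension $n\ge3$.

* Luo and Marković [LM] proved that in a closed hyperbolic manifold most geodesics of length about $L$ have tube radius at least $L^{-\kappa}$, for every $\kappa>3/(n-2)$.
* Han and Yang [HY] proved that in a finite-volume hyperbolic manifold the nonsimple closed geodesics are exponentially rare.

Burns and Matveev [BM, §5.6] ask whether there are infinitely many simple closed geodesics in variable negative curvature. They note that the answer is positive for surfaces and for generic metrics; see also [R].

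### New results

Recall that $M$ has *rank one* if some geodesic has no nonzero parallel normal Jacobi field. This includes all negatively curved manifolds. By rank rigidity, it includes every $M$ whose universal cover is irreducible and is not a symmetric space of higher rank. Let $h>0$ be the topological entropy of the geodesic flow.

**Theorem A.** *Let $M$ be a closed rank one manifold of nonpositive curvature and dimension $n\ge3$. There are $C,\alpha>0$ such that, for all $L\ge1$ and $\varepsilon\ge0$, at most*
$$C L^3e^{hL}(\varepsilon+e^{-L})^\alpha$$
*free homotopy classes contain a closed geodesic of length at most $L$ and tube radius at most $\varepsilon$.*

For large $L$ the total number of classes of length at most $L$ is at least $C^{-1}e^{hL}/L$ [K1]. Taking $\varepsilon=0$, and then $\varepsilon=L^{-\kappa}$ with $\kappa>4/\alpha$, gives the following.

**Corollary.** *Such a manifold has infinitely many simple closed geodesics. The proportion of classes of length at most $L$ containing a nonsimple geodesic is exponentially small in $L$. For some $\kappa$, the proportion containing a geodesic of tube radius at most $L^{-\kappa}$ tends to zero.*

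In constant curvature we find the exact size of the tube.

**Theorem B.** *Let $M$ be a closed hyperbolic $n$-manifold, $n\ge3$. Choose $c$ uniformly among the prime closed geodesics of length at most $L$. For every $x>0$,*
$$\lim_{L\to\infty}\mathbb P\big(\operatorname{tub}(c)>xL^{-2/(n-2)}\big)=\exp\Big(-\frac{\kappa_nx^{n-2}}{\operatorname{vol}M}\Big),\qquad \kappa_n=\frac{2^{n-3}\pi^{(n-2)/2}\,\Gamma(\frac n2)}{\Gamma(\frac{n-1}2)\,\Gamma(\frac{n+1}2)}.$$

So the sharp exponent in the theorem of Luo and Marković is $2/(n-2)$. In dimension three, $L^2\operatorname{tub}(c)$ converges in law to an exponential variable with mean $2\operatorname{vol}(M)/\pi$.

### Method

The proof in [LM] uses that closed geodesics are distributed according to Liouville measure, and the proof in [HY] uses polynomial equations on $SO(n,1)$. Neither is available in variable curvature. There the relevant measure is the Patterson–Sullivan measure, which is typically singular, and the dynamics is not conformal.

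Our main step is to show that this measure gives little mass to neighbourhoods of smooth curves (Section 3). A Lasota–Yorke inequality in $C^r$, for large $r$, shows that a smooth hypersurface misses a ball of definite size at a positive proportion of dynamical scales. Such *mean porosity* forces exponential decay of mass, an idea due in Euclidean space to Koskela and Rohde [KR]. Section 4 shows that self-intersecting rays lie on smooth curves of directions. Section 5, which is independent, proves Theorem B.

## 2. Preliminaries

In Sections 2–4, $M=\Gamma\backslash X$ is as in Theorem A, and $\iota=\min(1,\operatorname{inj}M)$. Geodesics have unit speed unless stated otherwise. Constants $C$ depend only on $M$ and on parameters already fixed.

We use three results of Knieper [K1, K2].

1. Balls of radius $R$ in $X$ have volume at most $Ce^{hR}$. Hence they are covered by $Ce^{hR}$ unit balls, and contain at most $Ce^{hR}$ points of any $\Gamma$-orbit.
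2. There is a $\Gamma$-equivariant family of finite measures $\nu_p$ on $\partial X$, of full support, with $d\nu_p/d\nu_q(\xi)=e^{-h\beta_\xi(p,q)}$. Here $\beta_\xi(p,q)=\lim_{z\to\xi}(d(p,z)-d(q,z))$.
3. The geodesic flow has a unique invariant probability measure $\mu$ of entropy $h$. It gives full measure to the rank one vectors.

Fix $o\in X$. All estimates will be uniform in $o$. Identify $\partial X$ with the unit sphere $\Sigma\subset T_oX$, and write $\nu=\nu_o$, understood as an outer measure. Let $c_v$ be the ray with direction $v\in\Sigma$, and put
$$d_k(v,w)=d(c_v(k),c_w(k)),\qquad B_k(v,\rho)=\{w:d_k(v,w)<\rho\}.$$
The function $k\mapsto d_k(v,w)$ is convex and nondecreasing. Fact 2 gives
$$\nu\{v:c_v(k)\in B(z,R)\}\le C_Re^{-hk}\qquad(z\in X).\tag{1}$$

### Slow intervals

Following [BCFT], for a unit vector $v$ let $\lambda(v)\ge0$ be the least principal curvature, at the foot of $v$, of the horosphere centred at the backward endpoint of $v$. This is a continuous function on $T^1M$.

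Let $b\ge1$ bound the principal curvatures of all spheres of radius at least $1$. Spheres are at least as curved as the corresponding horospheres. So $\lambda\le b$, and every normal Jacobi field with $J(0)=0$ satisfies
$$|J|'\ge\lambda(\dot c)|J|\ \text{ on }(0,\infty),\qquad |J|'\le b|J|\ \text{ on }[1,\infty).\tag{2}$$

If $\lambda(\dot c(t))=0$, then by convexity some nonzero unstable normal Jacobi field has constant length on $(-\infty,t]$, and so is parallel there. Letting $t\to\infty$ shows that $\lambda$ cannot vanish along an entire rank one geodesic. By Fact 3 we can therefore fix $a>0$ with $\int\lambda(\pm v)\,d\mu(v)>4a$ for both signs.

An interval $[i,j]$ with integer endpoints is *slow* for $c$ if $\int_i^j\lambda(\pm\dot c)\le4a(j-i)$ for at least one sign.

**Lemma 1.** *There is $\eta>0$ with the following property. Let $0\le i<j\le k$. The points $c(k)$, over all geodesics with $d(c(0),o)\le1$ for which $[i,j]$ is slow, can be covered by $Ce^{hk-\eta(j-i)}$ unit balls.*

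*Proof.* Fix a sign. Take a maximal $(l,\iota/2)$-separated set among the vectors in $T^1M$ with $\int_0^l\lambda(\pm\dot c)\le4al$. Suppose the cardinalities of these sets have upper exponential growth rate at least $h$. The usual proof of the variational principle [W, Theorem 8.6] then gives a limit of their orbit averages with entropy at least $h$. The integral of $\lambda(\pm\,\cdot)$ against this limit is at most $4a$, contradicting Fact 3.

So the cardinalities are at most $Ce^{(h-\eta)l}$. On lifting to $X$, each unit ball containing $c(i)$ gives at most $Ce^{(h-\eta)(j-i)}$ unit balls for $c(j)$. Apply Fact 1 on $[0,i]$ and $[j,k]$. ∎

### Charts and good times

For $k\ge1$, write the sphere of radius $k$ about $o$, in normal coordinates at $c_v(k)$, as a graph over its tangent plane. This gives a chart $\chi_{v,k}$ from a ball in $\mathbb R^{n-1}$ of uniform radius $\delta_0\le1$ into $\Sigma$. It satisfies $\chi_{v,k}(0)=v$, is 2-bi-Lipschitz for $d_k$, and has image containing $B_k(v,\delta_0/2)$.

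Fix $\delta<\delta_0/100$ so small that the following holds. If two geodesic segments of length at least $1/2$ have corresponding endpoints within $20\delta$, then the values of $\lambda(\pm\dot c)$ at proportional parameters differ by less than $a$. Let $\Delta\subset\mathbb R^{n-1}$ be the closed ball of radius $\delta$ about $0$.

Put $Z_v(j)=\int_0^j\lambda(\dot c_v)-2aj$. An integer $k\ge1$ is a *good time* for $v$ if $Z_v(k)\ge Z_v(j)$ for all integers $0\le j\le k$. These are Pliss times.

**Lemma 2.** *Let $k$ be good for $v$. Put $c(x,u)=c_{\chi_{v,k}(x)}(u)$ for $x\in10\Delta$ and $0\le u\le k$. Uniformly in $v$ and $k$:*

*(i) $|\partial_xc(x,u)|\le Ce^{-a(k-u)}$.*

*(ii) The derivatives of $c(x,u)$ of each order are bounded.*

*(iii) If $d_k(v,w)\le2\delta$ and $0<\rho\le\delta$, then $\nu(B_k(w,\rho))\ge C_\rho^{-1}e^{-hk}$.*

By (i) we may fix an integer $K\ge1$ such that
$$d_u\le d_k/100\quad\text{on }\chi_{v,k}(10\Delta),\qquad\text{if $k$ is good for $v$ and }0\le u\le k-K.\tag{3}$$

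*Proof.* (i) Along $c(x,\cdot)$ put $\Lambda(u,z)=\int_u^z\lambda(\dot c)$. Goodness and the choice of $\delta$ give $\Lambda(u,k)\ge a(k-u)-C$. Apply (2).

(ii) For $I=(i_1,\dots,i_j)$ put $W_I=\nabla_{i_1}\cdots\nabla_{i_{j-1}}\partial_{i_j}c$. We prove by induction on $j$ that
$$|W_I|+|W_I'|\le C_je^{-a_j(k-u)}$$
for some $a=a_1\ge a_2\ge\dots>0$. Derivatives involving $u$ are then controlled by the geodesic equation.

Differentiating the Jacobi equation and the Gauss lemma gives
$$W_I''+R(W_I,\dot c)\dot c=Q_I,\qquad\langle W_I,\dot c\rangle=q_I.$$
Here $Q_I$ and $q_I$ are sums of contractions of $\dot c$, curvature derivatives, and fields $W_{I'},W'_{I'}$ of order less than $j$. Every term contains at least one such field. It suffices to bound $W_I$, since $W_I'$ is then bounded by interpolation on unit intervals. The case $j=1$ is (i).

For $j\ge2$, induction gives $|Q_I|+|q_I|\le Ce^{-a_{j-1}(k-u)}$. In normal coordinates $c(x,k)=(x,H(x))$, so $W_I(k)=(0,\partial^IH)+O(1)$. The last coordinate direction is close to $\dot c$, so the bound on $q_I$ gives $|W_I(k)|\le C$.

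Let $W$ be the normal part of $W_I$. Let $S\ge0$ be the shape operator of the spheres about $o$, and put $Y=W'-SW$. The Riccati equation gives $Y'=-SY+Q_I^\perp$. Also $Y(0^+)=0$, because $W(0)=0$. Hence $|Y(u)|\le Ce^{-a_{j-1}(k-u)}$. Since $|W|'\ge\lambda|W|-|Y|$,
$$|W(u)|\le e^{-\Lambda(u,k)}|W(k)|+\int_u^ke^{-\Lambda(u,z)}|Y(z)|\,dz.$$
With $\sigma=a_{j-1}/(2b)\le1$ we have
$$\Lambda(u,z)\ge\sigma\Lambda(u,z)\ge\sigma\big(a(k-u)-b(k-z)-C\big).$$
This proves the claim with $a_j=\sigma a$.

(iii) Let $p=c_w(k)$. Let $\Omega\subset\partial X$ be the set of points seen from $p$ at angle less than $\vartheta$ from $\dot c_w(k)$. We claim that $\Omega\subset B_k(w,\rho)$ if $\vartheta=\vartheta(\rho)$ is small.

Otherwise, by connectedness, some $\xi\in\Omega$ has $d_k(\xi,w)=\rho$. By (3), or by $d_0=0$ if $k<K$, convexity gives $d_{k+2K}(\xi,w)\ge2\rho$. But the ray from $p$ to $\xi$ stays within $\rho$ of $c_\xi(k+\cdot)$, and for time $2K$ it stays within $C\vartheta$ of $c_w(k+\cdot)$. This is a contradiction when $C\vartheta<\rho$.

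Finally $\nu(\Omega)\ge e^{-hk}\nu_p(\Omega)$, and $\nu_p(\Omega)$ is bounded below by full support and cocompactness. ∎

## 3. Non-concentration near hypersurfaces and curves

Put $\theta=a/b$ and $D=b+2$. In this section $k,m\ge1$ are integers and $\chi=\chi_{v_0,k}$ is any chart. Call $v$ *rich* if it has at least $\theta m$ good times in $(k,k+m]$. Write $\|\cdot\|_r$ for the $C^r$ norm. All constants are independent of $v_0,k,m$.

**Proposition 3.** *There are $r\ge2$ and $\alpha_0>0$ with the following property. If $\varphi:\Delta\to\mathbb R$ satisfies $\|\varphi\|_r\le1$ and $|\nabla\varphi|\ge e^{-m}$ everywhere, then*
$$E=\{\chi(x):x\in\tfrac12\Delta,\ |\varphi(x)|\le e^{-Dm},\ \chi(x)\text{ is rich}\}$$
*satisfies $\nu(E)\le Ce^{-hk-\alpha_0m}$.*

*Proof.* By (1) we may assume that $m$ is large.

**Step 1: holes.** We find $\rho\in(0,\delta)$ and $\theta'>0$ such that every $v\in E$ has at least $\theta'm$ *porous times*. By this we mean good times $j\in(k,k+m]$ for which there is $w=w(v,j)$ with
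$$d_j(v,w)\le2\delta,\qquad B_j(w,\rho)\cap E=\emptyset.\tag{4}$$

Put $k_0=k$. Choose good times $k_1<\dots<k_N\le k+m$ for $v$, with $k_{i+1}-k_i\ge K$ for $i\ge0$ and $N\ge\theta m/(2K)$. Let $\chi_0=\chi$ and $\chi_i=\chi_{v,k_i}$ for $i\ge1$.

The inverse of a chart is a linear projection in normal coordinates. So by (3) and Lemma 2(ii), the maps $F_i=\chi_i^{-1}\chi_{i+1}$ send $\Delta$ into $\Delta$, satisfy $\|dF_i\|\le1/4$, and have uniformly bounded derivatives of each order.

Put $\varphi_i=\varphi\circ\chi^{-1}\circ\chi_i$, so that $\varphi_{i+1}=\varphi_i\circ F_i$. The chain rule gives $\|\varphi_{i+1}\|_r\le4^{-r}\|\varphi_i\|_r+C_r\|\varphi_i\|_{r-1}$. Interpolating the last norm between $C^r$ and $C^0$, we obtain
$$\|\varphi_{i+1}\|_r\le2^{-r}\|\varphi_i\|_r+A_r\|\varphi_i\|_0\tag{5}$$
for some $A_r\ge1$. On the other hand, the upper bound in (2) gives
$$\|\varphi_i\|_r\ge|\nabla\varphi_i(0)|\ge\tfrac14e^{-(b+1)m}.\tag{6}$$

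The rate in (6) does not depend on $r$. Fix $r$ so large that $2^{(1-r)\theta/(4K)}\le e^{-(b+2)}$.

Call $i<N$ *thick* if $A_r\|\varphi_i\|_0\ge2^{-r}\|\varphi_i\|_r$. By (5), a thick step multiplies the $C^r$ norm by at most $2A_r$, and any other step multiplies it by at most $2^{1-r}$. If there are $p\le N/2$ thick indices, then
$$\tfrac14e^{-(b+1)m}\le\|\varphi_N\|_r\le(2A_r)^pe^{-(b+2)m}.$$
So in all cases there are at least $m/C$ thick indices.

At a thick index $i\ge1$, the supremum of $|\varphi_i|$ is comparable to $\|\varphi_i\|_r$, which bounds the gradient. Hence $\Delta$ contains a ball $B(y,2\rho)$, of uniform radius, on which
$$|\varphi_i|\ge C^{-1}\|\varphi_i\|_r>e^{-Dm}.$$
The last inequality follows from (6). Then $w=\chi_i(y)$ satisfies (4) with $j=k_i$.

**Step 2: decay of mass.** Cover the integers in $(k,k+m]$ by $\lceil m/J\rceil$ consecutive blocks $[t,t+J)$, where $J$ is a large constant to be chosen. A block is *full* for $v$ if it contains at least $\theta'J/4$ porous times of $v$. For $m\ge J$, every $v\in E$ has at least $\theta'm/(2J)$ full blocks.

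Partition $E$ into at most $2^{m/J+1}$ parts according to the set of full blocks, and let $E'$ be one part. Taking unions over those $v\in E'$ for which $j$ is porous, set
$$V_j=\bigcup_vB_j(v,3\delta),\qquad H_j=\bigcup_vB_j(w(v,j),\rho/2).$$
Let $U_t=E'\cup\bigcup_{j\ge t}V_j$. These sets decrease with $t$.

Take a maximal $10\delta$-separated set of these $v$ for the metric $d_j$. The corresponding balls in $H_j$ are disjoint. So (1) and Lemma 2(iii) give $\nu(V_j)\le C\nu(H_j)$.

By Lemma 2(i) there is a constant $K_1$ such that $B_{j'}(v,3\delta)\subset B_j(v,\rho/2)$ whenever $j'\ge j+K_1$ is good for $v$. By (4), it follows that $H_j\subset U_j\setminus U_{j+K_1}$. Thus no point lies in more than $K_1$ of the sets $H_j$.

If $[t,t+J)$ is full, every point of $U_{t+J}$ lies in $V_j$ for at least $\theta'J/4$ indices $j$ of that block, because $d_j$ increases with $j$. Therefore
$$\frac{\theta'J}4\,\nu(U_{t+J})\le\sum_{t\le j<t+J}\nu(V_j)\le C\sum_{t\le j<t+J}\nu(H_j)\le CK_1\,\nu(U_t).$$
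Each full block thus gains a factor $C'/J$, with $C'$ independent of $J$. Since $\nu(U_{k+1})\le Ce^{-hk}$ by (1), for $J>C'$ we get
$$\nu(E)\le Ce^{-hk}\,2^{m/J}(C'/J)^{\theta'm/(2J)}.$$
Choose $J$ with $2(C'/J)^{\theta'/2}<1$. ∎

The next statement is the only place where $n\ge3$ is used in the proof of Theorem A. The curve need not be immersed.

**Proposition 4.** *There are $q$ and $\alpha_1\in(0,1)$ with the following property. Let $z:[-1,1]\to\mathbb R^{n-1}$ satisfy $\|z\|_q\le1$. The rich directions $\chi(x)$, with $x\in\frac12\Delta$ within $e^{-Dm}$ of the image of $z$, have measure at most $Ce^{-hk-\alpha_1m}$.*

*Proof.* Again assume that $m$ is large. Fix $q\ge\max(r,1+2b/h)$. Put $\vartheta=e^{-\beta m}$, where $\beta=\min(\alpha_0/2,1/(4r))$.

The set $\{|z'|\ge\vartheta\}$ is covered by $O(1/\vartheta)$ intervals on each of which, after a rotation of coordinates, $z_1'\ge\vartheta/2$. On such an interval $z_2=F(z_1)$, with $\|F\|_r\le C\vartheta^{-2r}$. Extend $F$ by its Taylor polynomials of order $r$ at the endpoints. Proposition 3 applies to
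$$\varphi(x)=C^{-1}\vartheta^{2r}(x_2-F(x_1)).$$
These intervals contribute at most $C\vartheta^{-1}e^{-hk-\alpha_0m}$ in total.

For the set $\{|z'|<\vartheta\}$ we use polynomial approximation, as in Yomdin's quantitative Sard theorem. Cut $[-1,1]$ into $O(\vartheta^{-1/(q-1)})$ intervals of length at most $\vartheta^{1/(q-1)}$. On each, $z'$ is within $\vartheta$ of a polynomial $P$ of degree at most $q-2$. The set $\{|P|\le2\vartheta\}$ contains $\{|z'|<\vartheta\}$ and has at most $q$ components. On each component $|z'|\le3\vartheta$.

So the remaining points $x$ lie in $O(\vartheta^{-h/(2b)})$ balls of radius $O(\vartheta)$. By (2), the corresponding sets of directions have bounded diameter at time $k+b^{-1}\log(1/\vartheta)$. By (1), each has measure at most $Ce^{-hk}\vartheta^{h/b}$. Their total contribution is at most $Ce^{-hk}\vartheta^{h/(2b)}$. ∎

## 4. Proof of Theorem A

### Rays

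**Proposition 5.** *There is $\alpha_2>0$ such that the following holds for all integers $T\ge m\ge1$. The set of $v\in\Sigma$ for which there are $\gamma\in\Gamma$, $t\in[T-1,T]$ and $s\in[1,t-\iota]$ with*
$$d(c_v(t),\gamma c_v(s))\le e^{-(D+1)m}\tag{7}$$
*has measure at most $CTe^{-\alpha_2m}$.*

*Proof.* Assume that $m$ is large. Put
$$g=\Big\lfloor\frac{\alpha_1m}{8b(n+3)}\Big\rfloor,\qquad Q=e^{4bg},$$
so that $Q^{n+3}\le e^{\alpha_1m/2}$.

Discard the directions having a slow interval $[i,j]\subset[0,\infty)$ with $j-i\ge g$ and $|j-T|\le2m$. By Lemma 1 and (1), they have measure at most $Cme^{-\eta g}$.

Let $v$ be a remaining direction. If $j\ge g$ and $|j-T|\le2m$, the maximum of $Z_v$ on the integers of $[0,j]$ is attained in $(j-g,j]$. So $v$ has good times
$$k'\in(T-1-g,T-1],\qquad k\in(T,T+g].$$
Moreover $Z_v(k+m)-Z_v(k)\ge2am$. The running maximum of $Z_v$ increases only at good times, and by at most $b$ each time. Hence $v$ is rich for $(k,m)$.

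Let $J$ be a normal Jacobi field along $c_v$ with $J(0)=0$. By (3), $|J(k'-K)|\le|J(t)|/2$. Since $|J|$ is convex and nondecreasing, and $s\le t-\iota$,
$$|J(s)|\le\Big(1-\frac1{Cg}\Big)|J(t)|.\tag{8}$$

Fix $k$. Partition the corresponding solutions $(v,\gamma,s,t)$ of (7) into classes such that, within a class:

* $\gamma$ is constant;
* $v$ varies by at most $1/(2Q)$ in the metric $d_k$;
* $t$ varies by at most $1/Q$, and $s$ by at most $1/Q^2$.

At most $CTQ^{n+3}e^{hk}$ classes are needed. Indeed, Fact 1 bounds the number of choices for $v$, and approximate values of $v,s,t$ leave boundedly many choices for $\gamma$.

Choose $(v_0,\gamma,s_0,t_0)$ in a class. Put $\chi=\chi_{v_0,k}$ and $p=c_{v_0}(t_0)$, and define
$$G(x,t;s)=\exp_p^{-1}c_{\chi(x)}(t)-\exp_p^{-1}\gamma c_{\chi(x)}(s).$$
By Lemma 2(ii), $G$ has uniformly bounded derivatives near $(0,t_0;s_0)$. Let $A$ be its derivative at that point in the $n$ variables $(x,t)$.

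Let $J$ be the Jacobi field corresponding to $\xi\in\mathbb R^{n-1}$. The map $\exp_p^{-1}$ is 1-Lipschitz, and its derivative at $p$ is the identity. So (8) gives
$$|A(\xi,\tau)|\ge|J(t_0)+\tau\dot c|-|J(s_0)|\ge\frac1{Cg}|J(t_0)+\tau\dot c|.$$
By (2), $|J(t_0)|\ge\frac12e^{-b(g+1)}|\xi|$. Since $J\perp\dot c$, the map $A$ is invertible and $\|A^{-1}\|\le Q^{1/2}$.

For $|y|\le2$ and $|u|\le1$ put
$$H(y,u)=QA^{-1}G\big((0,t_0)+y/Q;\ s_0+u/Q^2\big).$$
Then $H(y,u)-y$ has $C^q$ norm $O(Q^{-1/2})$. By the implicit function theorem, the zero set of $H$ is a graph $y=y(u)$ with $\|y(\cdot)\|_q\le1$, and $|y-y(u)|\le2|H(y,u)|$.

Let $z(u)$ be the $x$-component of $y(u)/Q$. Every direction $\chi(x)$ in the class has $x$ within $2Q^{1/2}e^{-(D+1)m}\le e^{-Dm}$ of the curve $z$. By Proposition 4, these directions have measure at most $Ce^{-hk-\alpha_1m}$. Summing over the classes and the $g$ values of $k$ gives $CgTe^{-\alpha_1m/2}$. ∎

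### Closed geodesics

By Fact 1, multiply covered geodesics account for $O(Le^{hL/2})$ classes. It therefore suffices to prove the bound for prime geodesics of length $\ell\in(L-1,L]$, with $L$ an integer, and then to sum with $\alpha<h/2$. By Fact 1 we may also assume that $L$ is large and $\varepsilon$ is small.

Let $c$ be a lift of such a geodesic with tube radius at most $\varepsilon$. Let $\gamma_c$ be the deck transformation translating $c$ by $\ell$. There are $\gamma\in\Gamma$ not preserving $c$, and times $s,t$, with $d(c(t),\gamma c(s))\le2\varepsilon$.

Multiplying $\gamma$ by a power of $\gamma_c$, and exchanging $s,t$ if necessary, we arrange $0\le t-s\le\ell/2$. Since $\gamma\ne1$, we have $t-s\ge2\iota-2\varepsilon$. Shift the parameter so that $s,t\in[\ell/4,3\ell/4]$.

Fix a finite subset of $X$ whose $\Gamma$-orbit is $\delta$-dense. After changing the lift, $d(c(0),o)\le\delta$ for some $o$ in that set. We treat each $o$ separately. It suffices to count the orbit points $\gamma_co$, which lie within $\delta$ of $c(\ell)$.

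By Lemma 1, the geodesics with a slow interval in $[0,\ell]$ of length at least $L/10$ give at most $CL^2e^{(h-\eta/10)L}$ classes. Discard them.

For a remaining $c$, let $v$ be the direction from $o$ to $c(\ell)$. The ray $c_v$ stays within $\delta$ of $c$ on $[0,\ell]$. Maximising $Z_v$ over the integers of $[0,L-1]$ gives a good time $k\in[0.89L,L-1]$.

**Claim.** *For every $w\in B_k(v,\delta)$, each point of $c([\ell/4,3\ell/4])$ is within $Ce^{-aL/10}$ of $c_w$.*

To see this, join $c|_{[0,k]}$ to $c_w|_{[0,k]}$ by a family of geodesics, affinely parametrised on $[0,k]$, whose endpoints move along segments of length at most $2\delta$. The variation field is bounded, by convexity. Its normal part is $J_1+J_2$, where $J_1(0)=0$ and $J_2(k)=0$.

Along each geodesic of the family, both functions $\lambda(\pm\dot c)$ have average at least $3a$ on integer intervals of length at least $L/10$. Apply (2) forwards to $J_1$ and backwards to $J_2$. Both are $O(e^{-aL/10})$ on $[0.2L,0.77L]$. Now follow a trajectory orthogonal to the geodesics of the family. Its parameter changes by $O(1)$, and its length is $O(e^{-aL/10})$. This proves the claim.

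Let $m$ be the largest integer with $e^{-(D+1)m}\ge2\varepsilon+2Ce^{-aL/10}$. Then $m\le L/10$. By the claim, every $w\in B_k(v,\delta)$ satisfies the condition of Proposition 5 for some integer $T\in[L/5,L]$. So all these balls lie in one set of measure at most $CL^2e^{-\alpha_2m}$.

Fix $k$ and take a maximal $2\delta$-separated set of the directions $v$ for $d_k$. By Lemma 2(iii), it has at most $CL^2e^{hk-\alpha_2m}$ elements. By Fact 1, each element accounts for at most $Ce^{h(L-k)}$ points $\gamma_co$. Summing over $k$ gives $CL^3e^{hL-\alpha_2m}$ classes. By the choice of $m$, this proves Theorem A. ∎

## 5. Proof of Theorem B

Now $M=\Gamma\backslash\mathbb H^n$ has volume $V$. We keep $\iota$ and otherwise reset the notation. Let $g_t$ be the geodesic flow. Let $\mu$ be the Liouville probability measure on $T^1M$, and also its lift to $T^1\mathbb H^n$. A *random segment* is a geodesic segment whose initial vector has law $\mu$.

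We use the closing lemma and two other classical facts.

* The number of oriented prime closed geodesics of length at most $L$ is asymptotic to $e^{(n-1)L}/((n-1)L)$ [M].
* The averages of a continuous function on $T^1M$ over strong stable balls of radius $R$ converge uniformly to its integral as $R\to\infty$ [BMa].

By the first fact, it suffices to prove the theorem for oriented prime geodesics with length in $(L-1,L]$.

### Cutting a closed geodesic into independent pieces

**Lemma 6.** *Fix $N\ge2$ and $\eta>0$, and put $B=L/N$. Let $c$ be a uniformly random oriented prime closed geodesic with length in $(L-1,L]$, with a uniformly random base point. There is $R_0$ such that, for large $L$, one can couple $c$ with independent random segments $\sigma_1,\dots,\sigma_N$ of length $B$ as follows. With probability at least $1-\eta$, for every $i$, the segments $c|_{[(i-1)B,iB]}$ and $\sigma_i$ have lifts with corresponding endpoints within $R_0$.*

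*Proof.* We use a cyclic version of Margulis's counting argument. Let $\psi_0$ be the probability density proportional to $e^{(n-1)u}1_{[-1,0]}(u)$. Choose a continuous compactly supported probability density $f$ on $\mathbb R^N$ such that the density $\psi$ of the sum of the coordinates is close to $\psi_0$ in $L^1$.

Choose a continuous isometry-invariant kernel $k\ge0$ on $T^1\mathbb H^n\times T^1\mathbb H^n$. We take it positive on the diagonal, supported within distance $\delta$ of it, and with $\int k(v,w)\,d\mu(w)=1$. Let $K$ be the induced kernel on $T^1M$. With $v_{N+1}=v_1$, consider the measure
$$\rho_L=f(t)\prod_{i=1}^NK(g_{B+t_i}v_i,v_{i+1})\;d\mu^N(v)\,dt.$$
The parameters are chosen in the order $f,\delta,R,L$, where $R$ appears below.

*Comparison with independent vectors.* Move each $v_i$ independently to a uniform point $v_i'$ of its strong stable ball of radius $R$. The associated averaging operator $A_R$ is symmetric for $\mu$, and $d(g_{B+t_i}v_i,g_{B+t_i}v_i')\to0$ uniformly as $L\to\infty$. So the resulting density of $(v',t)$ is
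$$f(t)\Big(\prod_i\big(A_RK(g_{B+t_i}v_i',\cdot)\big)(v'_{i+1})+o(1)\Big).$$
The functions $K(w,\cdot)$ form a compact family, and each has integral $1$. For large $R$ the product is therefore uniformly close to $1$. Thus $\rho_L$ has mass close to $1$, and the law of $v'$ is close to $\mu^N$ in total variation.

*Comparison with closed geodesics.* Unfolding writes $\rho_L$ as a sum over conjugacy classes $[\gamma]$. The term for $\gamma$ is given by the same formula on $(T^1\mathbb H^n)^N\times\mathbb R^N$, modulo the centraliser of $\gamma$, with $k$ in place of $K$ and $v_{N+1}=\gamma v_1$. By the closing lemma, $\gamma\ne1$ and the $N$ segments follow its axis within distance $O(\delta)$.

Suppose $\gamma$ is primitive, of length $\ell$. Parametrise the $i$th segment by its endpoints $p_i,q_i$. Then $d\mu(v_i)\,dt_i$ is a constant multiple of
$$\frac{dp_i\,dq_i}{\sinh^{n-1}(B+t_i)}.$$
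In Fermi coordinates about the axis, write $p_i=(s_i,x_i)$ and $q_i=(s_{i+1}-\tau_i,y_i)$. Here $s_{N+1}=s_1+\ell$, and $x_{N+1}$ is the image of $x_1$ under the orthogonal holonomy of $\gamma$. The variables $x_i,y_i,\tau_i$ are $O(\delta)$, and $B+t_i=s_{i+1}-s_i+O(\delta)$.

As $L\to\infty$, the initial vector at $p_{i+1}$ approaches the vector pointing to the forward end of the axis. The final vector at $q_i$ approaches the vector pointing away from the backward end. Hence the $i$th kernel equals $k_0(\tau_i,y_i,x_{i+1})+o(1)$, for a function $k_0$ independent of $\gamma$.

Integrate over these variables, over $s_1\in[0,\ell)$, and over $s_2,\dots,s_N$. The mass of $[\gamma]$ is
$$C_\delta\,\ell e^{-(n-1)\ell}\big(\psi(\ell-L)+e_\gamma\big),$$
where $C_\delta>0$ is independent of $\gamma$ and $L$, and $\lim_{\delta\to0}\limsup_{L\to\infty}\sup_\gamma|e_\gamma|=0$. The mass vanishes unless $\ell-L=O(1)$. Imprimitive classes obey the same upper bound, and there are only $O(Le^{(n-1)L/2})$ of them, so they are negligible.

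By the prime geodesic theorem, the point masses $\ell e^{-(n-1)\ell}$ placed at the points $\ell-L$ converge locally to Lebesgue measure. Replacing $\psi+e_\gamma$ by $\psi_0$ thus changes the normalised law of $[\gamma]$ only slightly. The resulting weights are proportional to $\ell$ on $(L-1,L]$, so they are asymptotically uniform.

Given $\gamma$, the coordinate $s_1$ is uniform modulo $\ell$, by translation invariance along the axis. Also $s_i=s_1+(i-1)B+O(1)$. The segments generated by $v_i$ and $v_i'$ stay within distance $R$. Combining the two comparisons gives the coupling. ∎

### Close approaches of independent segments

Let $\varepsilon\sim2xL^{-2/(n-2)}$ and $B\sim L/N$. From now on implied constants depend only on $M$ and $x$, and $o(1)$ refers to $L\to\infty$ with $N$ fixed. Note that $B^2\varepsilon^{n-2}=O(N^{-2})$.

**Lemma 7.** *Let $\sigma_1,\dots,\sigma_N$ be independent random segments of length $B$.*

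*(i) With probability $1-O(1/N)$, no $\sigma_i$ has two points within $2\varepsilon$ in $M$ whose parameters differ by at least $\iota$.*

*(ii) The probability that $d(\sigma_i,\sigma_j)>\varepsilon$ for all $i\ne j$ is $\exp(-\kappa_nx^{n-2}/V)+O(1/N)+o(1)$.*

*Proof.* Fix $p,z\in M$, and let $\sigma$ start at $p$ in a uniformly random direction. There are $O(e^{(n-1)j})$ lifts of $z$ at distance about $j$ from a lift of $p$. The $3\varepsilon$-ball about such a lift has visual measure $O(\varepsilon^{n-1}e^{-(n-1)j})$, provided the distance is at least $\iota/8$. Hence
$$\mathbb P\big(d(\sigma(t),z)\le3\varepsilon\text{ for some }\iota/4\le|t|\le B\big)=O(B\varepsilon^{n-1}).\tag{9}$$

For (i), apply (9) with $p=z=\sigma_i(u)$ and sum over $u$ in an $\varepsilon$-grid. This gives probability $O(B^2\varepsilon^{n-2})$ for each $i$, an estimate also proved in [LM].

For (ii), let $\sigma,\sigma'$ be two of the segments, with lifts $\tilde\sigma,\tilde\sigma'$. Put
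$$Z=\#\{\gamma\in\Gamma:d(\tilde\sigma,\gamma\tilde\sigma')\le\varepsilon\}.$$

*First moment.* Give $T^1\mathbb H^n$ the product of volume and the uniform probability on directions. Then $V\,\mathbb E(Z\mid\sigma)$ is the measure of the vectors whose segment of length $B$ comes within $\varepsilon$ of $\tilde\sigma$. Closest approaches at an endpoint of either segment contribute $O(B\varepsilon^{n-1})$. By translation invariance in the two parameters, interior closest approaches contribute $B^2I(\varepsilon)$, with $I$ independent of $B$.

To compute $I$, take both lengths equal to $\varepsilon$ and rescale by $1/\varepsilon$. In the Euclidean limit, two unit segments at angle $\phi$ have an interior closest approach of length at most $1$ for a set of relative positions of volume $\omega_{n-2}\sin\phi$. Here $\omega_{n-2}=\pi^{(n-2)/2}/\Gamma(n/2)$ is the volume of the unit $(n-2)$-ball. The mean of $\sin\phi$ is
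$$s_n=\frac{\Gamma(n/2)^2}{\Gamma(\frac{n-1}2)\Gamma(\frac{n+1}2)}.$$
By dominated convergence, $I(\varepsilon)\sim s_n\omega_{n-2}\varepsilon^{n-2}$. Since $\kappa_n=2^{n-3}s_n\omega_{n-2}$, we obtain, uniformly in $\sigma$,
$$\mathbb E(Z\mid\sigma)=\frac{2\kappa_nx^{n-2}}{VN^2}+o(1).\tag{10}$$

*Multiple approaches.* For each $\gamma$ counted by $Z$, choose parameters with $d(\tilde\sigma(s_\gamma),\gamma\tilde\sigma'(t_\gamma))\le\varepsilon$. If $\gamma\ne\gamma'$, the injectivity radius forces $|s_\gamma-s_{\gamma'}|>\iota/2$ or $|t_\gamma-t_{\gamma'}|>\iota/2$.

We count the $\gamma$ having a partner of the second kind. Round $t_\gamma$ to one of $O(B/\varepsilon)$ grid points $u$. The number of $\gamma$ with $d(\tilde\sigma,\gamma\tilde\sigma'(u))\le2\varepsilon$ depends only on $\sigma$ and the point $\sigma'(u)$. Its mean is $O(B\varepsilon^{n-1})$.

Given $\sigma$ and that point, the direction of $\sigma'$ at $u$ is uniform. Apply (9) to an $\varepsilon$-net of $\sigma$. The conditional probability that $\sigma'$ comes within $\varepsilon$ of $\sigma$ at a time at least $\iota/4$ from $u$ is $O(B^2\varepsilon^{n-2})$. Partners of the first kind are symmetric, so
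$$\mathbb E(Z;\,Z\ge2)=O\big((B^2\varepsilon^{n-2})^2\big)=O(N^{-4}).\tag{11}$$

*Poisson approximation.* We finish as for close pairs of independent points [SB]. Let $A_{ij}$ be the event $d(\sigma_i,\sigma_j)\le\varepsilon$. By (10) and (11),
$$\sum_{i<j}\mathbb P(A_{ij})=\kappa_nx^{n-2}/V+O(1/N)+o(1).$$
Each $A_{ij}$ is independent of the family of events involving neither $i$ nor $j$. For two distinct events sharing an index, conditioning on the shared segment and using (10) bounds their joint probability by $O(N^{-4})+o(1)$.

The Chen–Stein theorem [AGG, Theorem 1] compares the probability that no event occurs with $\exp(-\sum\mathbb P(A_{ij}))$. The error is at most the sum of the products of probabilities over pairs of events sharing an index, plus the sum of the joint probabilities over distinct such pairs. There are $O(N^3)$ pairs, so the error is $O(1/N)+o(1)$. ∎

### Conclusion

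Put $\varepsilon=2xL^{-2/(n-2)}$ and apply Lemma 6 with $\eta=1/N$. Call the part of a segment at distance at least $(\log L)^2$ from its ends its *core*. When the coupling succeeds, exponential convergence of geodesics in $\mathbb H^n$ shows that the core of the $i$th piece of $c$ lies within $o(\varepsilon)$ of $\sigma_i$, and conversely. This holds for the chosen lifts.

Suppose $\operatorname{tub}(c)\le\varepsilon/2$. Choose a shortest arc between distinct lifts, independently of the base point. The base point is uniform, so with probability $1-o(1)$ both feet of this arc lie in cores.

* If they lie in the same core, the exceptional event of Lemma 7(i) occurs.
* If they lie in different cores, then $d(\sigma_i,\sigma_j)\le(1+o(1))\varepsilon$ for some $i\ne j$.

Conversely, suppose the cores of $\sigma_i$ and $\sigma_j$, with $i\ne j$, come within $(1-o(1))\varepsilon$. Then $c$ has two points within $\varepsilon$ in $M$ which are more than $1$ apart along $c$. So $\operatorname{tub}(c)\le\varepsilon/2$.

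The cores of the $\sigma_i$ are themselves independent random segments of length $\sim L/N$. Lemma 7(ii) therefore applies to both comparisons, and gives
$$\mathbb P\big(\operatorname{tub}(c)>xL^{-2/(n-2)}\big)=\exp(-\kappa_nx^{n-2}/V)+O(1/N)+o(1).$$
Let $L\to\infty$ and then $N\to\infty$. ∎

## References

[AGG] R. Arratia, L. Goldstein, L. Gordon, *Two moments suffice for Poisson approximations: the Chen–Stein method*, Ann. Probab. 17 (1989).

[BCFT] K. Burns, V. Climenhaga, T. Fisher, D. Thompson, *Unique equilibrium states for geodesic flows in nonpositive curvature*, Geom. Funct. Anal. 28 (2018).

[BM] K. Burns, V. Matveev, *Open problems and questions about geodesics*, Ergodic Theory Dynam. Systems 41 (2021); arXiv:1308.5417.

[BMa] R. Bowen, B. Marcus, *Unique ergodicity for horocycle foliations*, Israel J. Math. 26 (1977).

[CR] T. Chinburg, A. Reid, *Closed hyperbolic 3-manifolds whose closed geodesics all are simple*, J. Differential Geom. 38 (1993).

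[GMT] D. Gabai, R. Meyerhoff, N. Thurston, *Homotopy hyperbolic 3-manifolds are hyperbolic*, Ann. of Math. 157 (2003).

[GT] D. Gabai, M. Trnkova, *Exceptional hyperbolic 3-manifolds*, arXiv:1305.4565.

[HY] X. H. Han, B. Yang, *Growth of simple closed geodesics in finite-volume hyperbolic manifolds*, arXiv:2608.29855.

[K1] G. Knieper, *On the asymptotic geometry of nonpositively curved manifolds*, Geom. Funct. Anal. 7 (1997).

[K2] G. Knieper, *The uniqueness of the measure of maximal entropy for geodesic flows on rank 1 manifolds*, Ann. of Math. 148 (1998).

[KR] P. Koskela, S. Rohde, *Hausdorff dimension and mean porosity*, Math. Ann. 309 (1997).

[Ku] S. Kuhlmann, *Geodesic knots in cusped hyperbolic 3-manifolds*, Algebr. Geom. Topol. 6 (2006).

[LM] Q. Luo, V. Marković, *Simple geodesics in closed hyperbolic manifolds*, arXiv:2608.29761.

[M] G. Margulis, *On Some Aspects of the Theory of Anosov Systems*, Springer, 2004.

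[R] H.-B. Rademacher, *Simple closed geodesics in dimensions $\ge3$*, arXiv:2208.03044.

[SB] B. Silverman, T. Brown, *Short distances, flat triangles and Poisson limits*, J. Appl. Probab. 15 (1978).

[W] P. Walters, *An Introduction to Ergodic Theory*, Springer, 1982.
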